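\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathbb U}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Boundary distance and proper holomorphic mappings]
{Boundary distance estimates and H\"older continuity of proper
holomorphic mappings without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
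Let $f:D\to D'$ be a proper holomorphic mapping between bounded
Lipschitz domains in $\CC^n$, and let $\delta$, $\delta'$ be the
distances to their boundaries. We prove that
$C^{-1}\delta(z)^{1/\alpha}\le\delta'(f(z))\le C\delta(z)^{\alpha}$
for some $\alpha>0$. This removes pseudoconvexity from the estimate
of Range and of Diederich and Forn{\ae}ss. Without pseudoconvexity,
the best earlier result was Edigarian's upper bound
$C\exp(-c\sqrt{\log(1/\delta)})$ for $C^1$ boundaries. An example
shows that, unlike in the plane, John domains cannot replace
Lipschitz domains. As an application, $f$ is H\"older continuous up
to the boundary if $\partial D'$ is semialgebraic and contains no
analytic disc, or if it lies locally in real-analytic sets that
contain no analytic disc.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

Throughout, $D$ and $D'$ are bounded domains in $\CC^n$, $\UU$ is the
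unit disc, and $B(z,r)$ is the open Euclidean ball. We write
$$\delta(z)=\dist(z,\partial D),\qquad
\delta'(w)=\dist(w,\partial D').$$
A set \emph{contains an analytic disc} if it contains the image of a
nonconstant holomorphic mapping of $\UU$. The letter $C$ stands for
positive constants that may change from line to line.

A holomorphic mapping $f:D\to D'$ is \emph{proper} if
$\delta'(f(z))\to0$ as $\delta(z)\to0$. Such a mapping is open and
surjective and has finite fibres. Its critical values form a proper
analytic subset of $D'$, and over the complement of this set $f$ is a
covering with a finite number $m$ of sheets, called the
\emph{multiplicity} (see \cite[Chapter 15]{Ru}).

\begin{definition}
The domain $D$ is a \emph{Lipschitz domain} if near each boundary
point, in suitable real orthonormal coordinates, it is the region
above the graph of a Lipschitz function. It is a \emph{John domain}
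if there are $z_0\in D$ and $c\in(0,1]$ such that each $z\in D$ can be
joined to $z_0$ by a curve $\gamma:[0,l]\to D$, parametrized by arc
length, with $\gamma(0)=z$ and
\begin{equation}\label{john}
\delta(\gamma(t))\ge ct,\qquad 0\le t\le l.
\end{equation}
\end{definition}
Every bounded Lipschitz domain is a John domain.

The classical proofs of boundary regularity of proper holomorphic
mappings begin with the following quantitative form of properness.

\begin{proposition}[Range \cite{Ra}, Diederich--Forn{\ae}ss
\cite{DF77,DF79}]\label{classical}
Let $D$ and $D'$ be pseudoconvex with $C^2$ boundaries, and let
$f:D\to D'$ be proper and holomorphic. Then for some $\alpha>0$
\begin{equation}\label{two}
C^{-1}\delta(z)^{1/\alpha}\le\delta'(f(z))\le C\delta(z)^{\alpha},
\qquad z\in D.
\end{equation}
\end{proposition}

The proof transports a bounded plurisubharmonic exhaustion function
by $f$ and applies the Hopf lemma. It works for pseudoconvex domains
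with corners (see \cite{CV}), and, with the exhaustion functions of
Harrington \cite{Ha}, for pseudoconvex Lipschitz domains. A domain
that is not pseudoconvex has no plurisubharmonic exhaustion function,
and the lack of \eqref{two} has been a basic obstacle in the mapping
problem for such domains. Accounts of that problem are given in
\cite{Fo}, \cite{DP98} and \cite{PSS}.

Recently Edigarian \cite{Ed} proved that for arbitrary bounded
domains with $C^1$ boundaries
\begin{equation}\label{edig}
\delta'(f(z))\le C\exp\Big(-c\sqrt{\log(1/\delta(z))}\Big)
\end{equation}
near $\partial D$. This was enough for him to show that proper
holomorphic mappings between bounded domains with smooth
real-analytic boundaries extend across the boundary. The right-hand
side of \eqref{edig} decays more slowly than every power of $\delta$.
As far as we know, it has remained open whether either inequality in
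\eqref{two} holds without pseudoconvexity. We show that both do.

\begin{thmA}
Let $D$ be a Lipschitz domain and $D'$ a John domain. There is
$\alpha=\alpha(D,D')>0$ such that every proper holomorphic mapping
$f:D\to D'$ satisfies
$$\delta'(f(z))\le C\delta(z)^{\alpha},\qquad z\in D,$$
with a constant $C=C(f)$.
\end{thmA}

\begin{thmB}
Let $D$ be a John domain and $D'$ a Lipschitz domain. There is
$\alpha=\alpha(D,D',m)>0$ such that every proper holomorphic mapping
$f:D\to D'$ of multiplicity $m$ satisfies
$$\delta(z)\le C\delta'(f(z))^{\alpha},\qquad z\in D,$$
with a constant $C=C(f)$.
\end{thmB}

Thus \emph{\eqref{two} holds for every proper holomorphic mapping
between bounded Lipschitz domains.}

\begin{remark}
Plane sectors show that the exponents can be arbitrarily small. The
John condition cannot be omitted. Indeed, in the cusp
$\{x+iy:|x|^{1/2}<y<1\}$ the point $iy$ lies at distance comparable
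to $y^2$ from the boundary and at hyperbolic distance at least $c/y$
from a base point, as $y\to0$. Hence Theorem~A fails for a conformal
mapping of $\UU$ onto the cusp, and Theorem~B fails for its inverse.

For conformal mappings in the plane, Koebe's theorem gives \eqref{two}
as soon as both domains are John domains. This is false in $\CC^2$:
by Proposition~\ref{example}, the Lipschitz condition cannot be
weakened to the John condition in either theorem, even for
biholomorphic mappings of pseudoconvex domains.
\end{remark}

Theorem~A leads to boundary regularity for domains with corners and
edges.

\begin{thmC}
Let $f:D\to D'$ be a proper holomorphic mapping of a Lipschitz domain
onto a John domain, and let $q\in\partial D'$ be a cluster value of
$f$ at $p\in\partial D$. Suppose that in some neighborhood of $q$ one
of the following holds:
\begin{enumerate}
\item $\partial D'$ lies in a real-analytic set that contains no
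analytic disc;
\item $\partial D'$ is semialgebraic and contains no analytic disc.
\end{enumerate}
Then $f$ is H\"older continuous on $D\cap B(p,\sigma)$ for some
$\sigma>0$. If one of these conditions holds near each point of
$\partial D'$, then $f$ extends H\"older continuously to
$\overline D$.
\end{thmC}

\begin{remark}
A compact real-analytic subset of $\CC^n$ contains no analytic disc
\cite{DF78}. So (1) holds everywhere if $D'$ is obtained from finitely
many bounded domains with real-analytic boundaries by unions,
intersections and differences. For pseudoconvex domains, H\"older
continuity was studied in \cite{Ra} and \cite{DF79}, and with corners
in \cite{Be}. Without pseudoconvexity, \cite{Ed} treats the case in
which both boundaries are smooth and real-analytic. The hypothesis on
discs cannot be dropped from Theorem~C; see
Proposition~\ref{example}.
\end{remark}

Three sections follow. In Section~2 we construct, on an arbitrary
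Lipschitz domain, a negative plurisubharmonic function comparable to
a power of the distance to the boundary \emph{of the envelope of
holomorphy}. It takes the place of the exhaustion function. In
Section~3 we prove Theorems~A and~B. Where the boundary of the
envelope is near, this function and the Hopf lemma give the estimate.
Where it is far, the mapping continues analytically and the Schwarz
lemma gives it. Section~3 also contains the example. In Section~4 we
prove Theorem~C and deduce an algebraicity theorem.

\section{Some lemmas}

Let $\pi:\widehat D\to\CC^n$ be the envelope of holomorphy of $D$. It
is a Riemann domain containing $D$, to which every holomorphic
function on $D$ extends. For $z\in D$ let $R(z)$ be the supremum of
those $r$ for which $\pi$ maps some neighborhood of $z$ in
$\widehat D$ homeomorphically onto $B(z,r)$. The corresponding
function on $D'$ is denoted by $R'$. If $D$ is pseudoconvex, then
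$R=\delta$.

\begin{lemma}[The main lemma]\label{main}
Let $D$ be a bounded Lipschitz domain. There are $\eta\in(0,1)$ and a
continuous plurisubharmonic function $u$ on $D$ such that
\begin{equation}\label{barrier}
\tfrac12R(z)^{\eta}\le-u(z)\le CR(z)^{\eta},\qquad z\in D.
\end{equation}
\end{lemma}

For pseudoconvex $D$ this is Harrington's theorem \cite{Ha}. The
method of patching translates of the distance function and then
taking an upper envelope over scales comes from Kerzman--Rosay
\cite{KR}, Demailly \cite{De} and \cite{Ha}. Their results cannot be
applied to $\widehat D$, which may have many sheets and whose boundary
is unknown. We shall see that the method needs only the values of $R$
on $D$, and these are controlled by the cones contained in $D$.

The proof rests on the next three lemmas.

\begin{lemma}\label{env}
For every bounded domain $D$ the following hold.
\begin{enumerate}
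\item $\delta\le R\le\diam D$.
\item $|R(z)-R(z')|\le|z-z'|$ if the segment $[z,z']$ lies in $D$.
\item $-\log R$ is plurisubharmonic on $D$.
\item If $h$ is bounded and holomorphic on $D$ and
$|z'-z|<\delta(z)$, then
\begin{equation}\label{schwarz}
|h(z')-h(z)|\le2\sup_D|h|\;\frac{\delta(z)}{R(z)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The extension of $h$ to $\widehat D$ takes no new values, since
$1/(h-b)$ extends as well when $b\notin h(D)$. Therefore the
restriction of $h$ to $B(z,\delta(z))$ continues holomorphically to
$B(z,R(z))$, with modulus at most $\sup_D|h|$. The Schwarz lemma gives
(4). The choice $h(\xi)=\xi_1-z_1$ gives $R(z)\le\diam D$, and
$\delta\le R$ is clear.

If $|z'-z|<\delta(z)$, then the ball of radius $R(z)-|z'-z|$ about
$z'$ lies in $B(z,R(z))$, so $R(z')\ge R(z)-|z'-z|$. Subdividing a
segment and using symmetry we get (2).

Statement (3) is the classical theorem of Oka that on a Riemann domain
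of holomorphy the negative logarithm of the Euclidean boundary
distance is plurisubharmonic (see \cite[Section 5.4]{Ho} or
\cite[Chapter 2]{JP}), restricted to $D$.
\end{proof}

We shall twice use the elementary inequality
\begin{equation}\label{elem}
\max\{ct,\,x-t\}\ge\tfrac c3(x+t),\qquad x,t\ge0,\quad0<c\le1,
\end{equation}
which follows by considering $x\ge2t$ and $x<2t$ separately.

\begin{lemma}\label{cones}
Let $D$ be a bounded Lipschitz domain. There are finitely many open
sets $U_j\Subset V_j$ with $\overline D\subset\bigcup U_j$, vectors
$\nu_j$ with $|\nu_j|\le1$, and numbers $c\in(0,1]$, $t_0>0$ such
that, for $z\in D\cap V_j$ and $0\le t\le t_0$,
\begin{equation}\label{cone}
z+t\nu_j\in D,\qquad\delta(z+t\nu_j)\ge ct,
\end{equation}
\begin{equation}\label{shift}
\tfrac c3\,(R(z)+t)\le R(z+t\nu_j)\le R(z)+t.
\end{equation}
\end{lemma}

\begin{proof}
Near a boundary point $D$ lies above the graph of a function with
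Lipschitz constant $L$. There \eqref{cone} holds with the upward unit
vector and $c=(1+L^2)^{-1/2}$. Cover $\partial D$ by finitely many
such neighborhoods. Cover the rest of $D$ by
$U_0\Subset V_0\Subset D$, put $\nu_0=0$, and decrease $t_0$ so that
$\delta\ge t_0$ on $V_0$.

The segment $[z,z+t\nu_j]$ lies in $D$. By Lemma~\ref{env} and
\eqref{cone},
$$\max\{ct,\,R(z)-t\}\le R(z+t\nu_j)\le R(z)+t,$$
and \eqref{shift} follows from \eqref{elem}.
\end{proof}

\begin{lemma}\label{scale}
Let $D$ and $t_0$ be as in Lemma~\ref{cones}. There is $A\ge1$ such
that for every $t\in(0,t_0]$ there is a continuous plurisubharmonic
function $\psi_t$ on $D$ with
\begin{equation}\label{psi}
-A\le\psi_t+\log(R+t)\le-1.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\log(3/c)>0$. The function $\psi_{j,t}(z)=-\log R(z+t\nu_j)$ is
continuous and plurisubharmonic on $D\cap V_j$, and by \eqref{shift}
\begin{equation}\label{local}
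0\le\psi_{j,t}+\log(R+t)\le a.
\end{equation}
Choose $\chi_j\in C_0^\infty(V_j)$ with $0\le\chi_j\le1$ and
$\chi_j=1$ on $U_j$. Choose $b$ so large that all the functions
$2a\chi_j+b|z|^2$ are plurisubharmonic. For $z\in D$ set
$$\Psi_t(z)=\max_{j:\,z\in V_j}
\big(\psi_{j,t}(z)+2a\chi_j(z)+b|z|^2\big).$$
At each point some $\chi_i$ equals $1$. By \eqref{local}, an index $j$
with $\chi_j(z)=0$ therefore never gives the maximum at $z$. If
$z_*\notin V_j$, then $\chi_j$ vanishes near $z_*$. So near any
$z_*\in D$ the maximum may be taken over the fixed set
$\{j:z_*\in V_j\}$, and $\Psi_t$ is continuous and plurisubharmonic.

By \eqref{local}, $\Psi_t+\log(R+t)$ is bounded uniformly in $t$.
Subtracting a constant from $\Psi_t$ gives $\psi_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{main}]
Put
$$\Lambda=\max\{2,\,t_0^{-1}\diam D\},\qquad A_1=A+\log(1+\Lambda).$$
Choose $M>2\Lambda$ with $\log(M/2)>2A_1$, and define $\eta\in(0,1)$
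by $(2M)^\eta=2$. For $t$ in the set $T=\{2^{-k}t_0:k=0,1,\dots\}$
let $v_t=t^\eta(\psi_t+\log t)$. These functions are plurisubharmonic
on $D$, and \eqref{psi} gives
\begin{equation}\label{v}
t^\eta\Big(1+\log\big(1+\tfrac Rt\big)\Big)\le-v_t\le
t^\eta\Big(A+\log\big(1+\tfrac Rt\big)\Big).
\end{equation}

Fix $z\in D$, and let $\tau$ be the largest element of $T$ not
exceeding $R(z)$. Then $\tau\ge R(z)/\Lambda>2R(z)/M$, and by
\eqref{v}
\begin{equation}\label{good}
-v_\tau(z)\le A_1R(z)^\eta.
\end{equation}
On the other hand, if
\begin{equation}\label{window}
\frac{R(z)}{2M}\le t\le\frac{2R(z)}{M},
\end{equation}
then \eqref{v} gives
\begin{equation}\label{bad}
-v_t(z)\ge\tfrac12R(z)^\eta\log(M/2)>A_1R(z)^\eta.
\end{equation}

Now define
$$u(z)=\max\{v_t(z):t\in T,\ t\ge R(z)/M\}.$$
The upper bound in \eqref{barrier} follows from \eqref{good}. The
lower bound holds because every $t$ in this maximum satisfies
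$-v_t(z)\ge t^\eta\ge M^{-\eta}R(z)^\eta\ge R(z)^\eta/2$.

Finally, let $z_*\in D$ and let $z$ be so close to $z_*$ that
$1/2<R(z)/R(z_*)<2$. The two finite sets
$$\{t\in T:t\ge R(z)/M\}\quad\text{and}\quad
\{t\in T:t\ge R(z_*)/M\}$$
both contain the number $\tau$ associated with $z$, and they differ
only by numbers satisfying \eqref{window}. By \eqref{good} and
\eqref{bad}, those numbers do not affect the maximum at $z$. Hence
near $z_*$ the function $u$ is the maximum of a fixed finite family of
continuous plurisubharmonic functions.
\end{proof}

We also need the following standard weak form of the Hopf lemma.

\begin{lemma}\label{hopf}
Let $D$ be a bounded John domain. There is $N=N(D)>0$ such that every
negative continuous subharmonic function $v$ on $D$ satisfies
$\delta^N\le C|v|$ with a constant $C=C(v)$.
\end{lemma}

\begin{proof}
Let $\gamma:[0,l]\to D$ join $z$ to $z_0$ as in \eqref{john}; note
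that $l\le\delta(z_0)/c$. Put $r(s)=c(\delta(z)+s)/15$. By
\eqref{elem}, $\delta(\gamma(s))\ge5r(s)$. Define
$$s_0=0,\quad r_k=r(s_k),\quad s_{k+1}=\min\{l,s_k+r_k\},\quad
B_k=B(\gamma(s_k),r_k).$$
Then $r_k\le r_{k+1}\le2r_k$, and for $x\in B_k$ we have
$B_{k+1}\subset B(x,4r_k)\Subset D$. The mean value inequality on
$B(x,4r_k)$ gives
$$\inf_{B_k}|v|\ge4^{-2n}\inf_{B_{k+1}}|v|.$$
Until $s_k$ reaches $l$, the quantity $\delta(z)+s_k$ is multiplied by
$1+c/15$ at each step. So $l$ is reached after at most
$C+C\log(\diam D/\delta(z))$ steps, with $C$ depending only on $D$.
The last ball lies in $B(z_0,\delta(z_0)/5)$, where $|v|$ has a
positive lower bound. Since $z\in B_0$, the lemma follows.
\end{proof}

\section{Estimates for the distance to the boundary}

\begin{proof}[Proof of Theorem~A]
Let $u$ and $\eta$ be given by Lemma~\ref{main} for $D$. As in
\cite{Ra}, put
$$v(w)=\max\{u(z):f(z)=w\},\qquad w\in D'.$$
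This function is negative, and it is continuous because $f$ is open
and proper. It is plurisubharmonic off the analytic set of critical
values, and hence on all of $D'$. Let $N$ be given by
Lemma~\ref{hopf} for $D'$. Since $u(z)\le v(f(z))<0$, we obtain
\begin{equation}\label{A1}
\delta'(f(z))^N\le C|v(f(z))|\le C|u(z)|\le CR(z)^\eta.
\end{equation}

Next we use analytic continuation, as at the end of the proof of
\cite[Lemma~3.1]{Ed}. By \eqref{schwarz}, applied to the components of
$f$,
$$|f(z')-f(z)|\le C\delta(z)/R(z),\qquad z'\in B(z,\delta(z)).$$
Let $z'$ tend to a point of $\partial D$ nearest to $z$. Then
$\delta'(f(z'))\to0$, and therefore
\begin{equation}\label{A2}
\delta'(f(z))\le C\delta(z)/R(z).
\end{equation}
Multiplying \eqref{A1} by the $\eta$-th power of \eqref{A2} eliminates
$R$:
$$\delta'(f(z))^{N+\eta}\le C\delta(z)^\eta.$$
This is the assertion, with $\alpha=\eta/(N+\eta)$.
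\end{proof}

\begin{proof}[Proof of Theorem~B]
Now let $u$ and $\eta$ be given by Lemma~\ref{main} for $D'$, and $N$
by Lemma~\ref{hopf} for $D$. Fix $z\in D$ and put $w=f(z)$.
Lemma~\ref{hopf}, applied to $u\circ f$, gives
\begin{equation}\label{B1}
\delta(z)^N\le CR'(w)^\eta.
\end{equation}

Let $B'=B(w,\delta'(w))$, and let $G$ be the component of $f^{-1}(B')$
that contains $z$. The mapping $f:G\to B'$ is proper, hence onto.
Since $B'$ is not relatively compact in $D'$, the closure of $G$ meets
$\partial D$. Thus
\begin{equation}\label{B2}
\delta(z)\le\sup_{\xi\in G}|\xi-z|.
\end{equation}

Let $\xi\in G$ and $1\le i\le n$. Consider
$$h(w')=\prod_{f(x)=w'}(\xi_i-x_i),\qquad w'\in D',$$
where the $m$ points of the fibre are counted with multiplicity. The
function $h$ is holomorphic on $D'$, it is bounded by $(\diam D)^m$,
and it vanishes at $f(\xi)\in B'$. By \eqref{schwarz} for $D'$,
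$$|h(w)|\le\varepsilon^m,\qquad\text{where}\quad
\varepsilon^m=2(\diam D)^m\,\frac{\delta'(w)}{R'(w)}.$$
Hence $|\xi_i-x_i|\le\varepsilon$ for some $x\in f^{-1}(w)$. So the
projection of $G$ to the $i$-th coordinate plane is a connected set
covered by $m$ closed discs of radius $\varepsilon$, and its diameter
is at most $2m\varepsilon$. By \eqref{B2},
$\delta(z)\le2m\sqrt n\,\varepsilon$, that is,
\begin{equation}\label{B3}
\delta(z)^m\le C\delta'(w)/R'(w).
\end{equation}
From \eqref{B1} and \eqref{B3} we get
$\delta(z)^{N+m\eta}\le C\delta'(w)^\eta$. This is the assertion, with
$\alpha=\eta/(N+m\eta)$.
\end{proof}

Say that a function has \emph{polynomial growth} if it is bounded by
a multiple of a negative power of the distance to the boundary.

\begin{corollary}
Let $f:D\to D'$ be a proper holomorphic mapping between bounded
Lipschitz domains. Then a function $h$ has polynomial growth on $D'$
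if and only if $h\circ f$ has polynomial growth on $D$. Moreover
$\det f'\in L^{2+\varepsilon}(D)$ for some
$\varepsilon=\varepsilon(D,D')>0$.
\end{corollary}

\begin{proof}
The first statement is immediate from \eqref{two}. By Cauchy's
inequalities and Theorem~A,
$|\det f'|\le C\delta^{-n}\le C(\delta'\circ f)^{-n/\alpha}$. Changing
variables,
$$\int_D|\det f'|^{2+\varepsilon}\le
Cm\int_{D'}(\delta')^{-n\varepsilon/\alpha}.$$
On a Lipschitz domain the last integral is finite when
$n\varepsilon<\alpha$.
\end{proof}

The next example shows the limits of these results. Its target is the
part of the Hartogs triangle cut out by a winding half-plane, as in
the worm domains of Diederich and Forn{\ae}ss \cite{DFw}.

\begin{proposition}\label{example}
There are bounded pseudoconvex domains $D,D'\subset\CC^2$, with $D$
Lipschitz and $D'$ John, and a biholomorphic mapping $F:D\to D'$ such
that
\begin{equation}\label{expo}
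\delta'(F(z))\le C\exp(-c/\delta(z))
\end{equation}
along a curve tending to $\partial D$. Moreover $F$ has no limit at a
point $p\in\partial D$, although $\partial D'$ is a smooth
real-analytic hypersurface near one of the cluster values of $F$ at
$p$.
\end{proposition}

Thus the conclusion of Theorem~B fails for $F$, and that of Theorem~A
fails for $F^{-1}$.

\begin{proof}
For $x\ne0$ write $\ell=\log|x|$, and for $w\ne0$ write
$\zeta=1/w-1=s+it$. Define
$$D=\{(x,w):|\ell|<\pi/2,\ \ 0<t-\ell<s\},$$
$$D'=\{(z_1,z_2):|z_1|<|z_2|<1,\ \ \re(z_1e^{-i\log|z_2|})>0\},$$
$$F(x,w)=(z_1,z_2)=(e^{-\zeta},\,xe^{i\zeta}).$$
Then
$$|z_1|=e^{-s},\qquad|z_2|=e^{\ell-t},\qquad
z_1e^{-i\log|z_2|}=e^{-s}e^{-i\ell},$$
so $F(D)\subset D'$. A point of $D'$ determines $\zeta$ modulo
$2\pi i$, and exactly one choice puts $\ell=t+\log|z_2|$ in
$(-\pi/2,\pi/2)$. Hence $F$ is biholomorphic. The set $D$ is defined
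in $(\CC\setminus\{0\})^2$ by pluriharmonic inequalities, so both sets
are pseudoconvex. Since $s>0$ implies $|w|<1$, both are bounded.

\emph{$D$ is Lipschitz.} Its defining inequalities are equivalent to
$$|\ell|<\pi/2,\qquad-\im w>\ell|w|^2,\qquad
\re w+\im w>(1-\ell)|w|^2.$$
For fixed $\ell$, the last two are bounded by circles or lines in the
$w$-plane which cross at the angle $\pi/4$. The first does not involve
$w$. So at every boundary point the defining functions that vanish
there have independent gradients.

\emph{$D'$ is a John domain.} Put $a=z_1e^{-i\log|z_2|}$ and
$r=|z_2|$. In the coordinates $(a,r,\arg z_2)$, the set $D'$ is the
product of a circle with the convex set on which the concave function
$$\mu(a,r)=\min\{\re a,\ r-|a|,\ 1-r\}$$
is positive. In particular it is connected. Because $|z_1|<|z_2|$, the
function $\mu$ is locally $2$-Lipschitz on $D'$. It tends to zero at
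$\partial D'$, so $\delta'\ge\mu/2$. Starting from any point, keep
$\arg z_2$ fixed and follow the path
$$(1-\lambda)(a,r)+\lambda(\tfrac13,\tfrac23),\qquad0\le\lambda\le1.$$
Its speed in $\CC^2$ is at most $4$, and $\mu\ge\lambda/3$ along it.
Then rotate $z_2$ to the positive axis, keeping $\mu=1/3$. The
resulting curves satisfy \eqref{john}.

At the points $(1,\tau e^{-i\pi/8})$, with $\tau>0$ small, we have
$\delta\ge c\tau$, while at their images
$\delta'\le|z_1|=\exp(1-\tau^{-1}\cos(\pi/8))$. This is \eqref{expo}.

Finally, take $x=1$, $t=1$ and let $s\to\infty$. Then $(x,w)$ tends to
$p=(1,0)$, and $F(x,w)=(e^{-s-i},e^{-1+is})$ accumulates on the whole
circle $\{z_1=0,\ |z_2|=1/e\}$. Near this circle $\partial D'$ is the
smooth real-analytic hypersurface $\re(z_1e^{-i\log|z_2|})=0$.
\end{proof}

\section{Applications: the proof of Theorem~C}

\subsection{Analytic discs close to a singular set}

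\begin{definition}
A nonempty compact set $K\subset\CC^n$ \emph{satisfies the disc
inequality} if for every $M>0$ there are $C,\theta>0$ such that
\begin{equation}\label{disc}
|\varphi'(0)|\le C\Big(\sup_{\UU}\dist(\varphi,K)\Big)^\theta
\end{equation}
for all holomorphic $\varphi:\UU\to B(0,M)$.
\end{definition}

For smooth real-analytic boundaries an inequality of this kind is
proved in \cite[Lemma~4.1]{Ed}. The next lemma follows that proof,
with a weight that permits induction over singular strata. A germ of
a holomorphic curve $\gamma$ is called \emph{regular} if
$\gamma'(0)\ne0$. We use the convention $\dist(\cdot,\emptyset)=1$.

\begin{lemma}\label{jets}
Let $K_1\subset K$ be compact subanalytic sets, $K\neq\emptyset$, and
let $r$ be a real-analytic function near $K$ that vanishes on $K$.
Suppose that, for some $k\ge1$, the function $r\circ\gamma$ vanishes
at $0$ to order at most $k$ for every regular germ $\gamma$ with
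$\gamma(0)\in K\setminus K_1$. Then for every $M$ there are
$C,\theta>0$ such that
$$|\varphi'(0)|\,\dist(\varphi(0),K_1)\le C\varepsilon^\theta$$
whenever $\varphi:\UU\to B(0,M)$ is holomorphic and
$\dist(\varphi,K)\le\varepsilon$ on $\UU$.
\end{lemma}

\begin{proof}
The left-hand side is bounded, so we may assume that $\varepsilon>0$
is small. A translation of $\varphi$ by a vector of length at most
$\varepsilon$ changes the left-hand side by at most $M\varepsilon$. So,
after doubling $\varepsilon$ and increasing $M$, we may also assume
$\varphi(0)\in K$.

On the compact subanalytic set
$$E=\{a=(a_0,\dots,a_k):a_0\in K,\ |a_j|\le M\text{ for }j\ge1\}$$
consider
$$Q(a)=\sum_{i+j\le k}
\big|\partial^i\bar\partial^j(r\circ\gamma_a)(0)\big|^2,\qquad
\gamma_a(\zeta)=\sum_{j=0}^ka_j\zeta^j.$$
By hypothesis $|a_1|\dist(a_0,K_1)$ vanishes wherever $Q$ does. Both
functions are continuous and subanalytic on $E$. The {\L}ojasiewicz
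inequality \cite[Theorem~6.4]{BM} then gives $C,\kappa>0$ with
\begin{equation}\label{loj}
|a_1|\dist(a_0,K_1)\le CQ(a)^\kappa,\qquad a\in E.
\end{equation}

Let $a\in E$ consist of the first Taylor coefficients of $\varphi$. We
have $|r\circ\varphi|\le C\varepsilon$, and the derivatives of
$r\circ\varphi$ of order $k+1$ are uniformly bounded for
$|\zeta|\le1/2$. Hence the Taylor polynomial of $r\circ\varphi$ of
degree $k$ is bounded by $C\varepsilon$ on the disc of radius
$\varepsilon^{1/(k+1)}$, and its coefficients are at most
$C\varepsilon^{1/(k+1)}$. This polynomial is also the Taylor
polynomial of $r\circ\gamma_a$. Thus $Q(a)\le C\varepsilon^{2/(k+1)}$,
and \eqref{loj} completes the proof.
\end{proof}

\begin{proposition}[D'Angelo \cite{DA82,DA93}]\label{dangelo}
Let $H$ be a smooth real-analytic hypersurface in a complex Euclidean
space, and suppose that no analytic disc in $H$ passes through
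$q\in H$. Then $q$ is a point of finite type, and the type is bounded
near $q$. In particular, regular holomorphic curves have bounded order
of contact with $H$ at the points of a neighborhood of $q$.
\end{proposition}

\begin{lemma}\label{analytic}
Let $X$ be a real-analytic subset of a neighborhood of $q\in X$ that
contains no analytic disc. Then $X\cap\overline{B(q,\rho)}$ satisfies
the disc inequality for all small $\rho$.
\end{lemma}

\begin{proof}
Near $q$ write $X=\{r=0\}$ with $r\ge0$ real-analytic, and consider
the smooth hypersurface
$$H=\{(z_0,z):\re z_0+r(z)=0\}\subset\CC^{1+n}.$$
On a holomorphic curve in $H$ through $(0,q)$, the function $\re z_0$
has an interior maximum. Hence $z_0=0$ on the curve, the curve lies in
$\{0\}\times X$, and it is constant. Apply Proposition~\ref{dangelo}
to the curves $(0,\gamma)$. It shows that the hypothesis of
Lemma~\ref{jets} holds with $K=X\cap\overline{B(q,\rho)}$ and
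$K_1=\emptyset$.
\end{proof}

\begin{lemma}\label{algebraic}
A nonempty compact semialgebraic set $K$ that contains no analytic
disc satisfies the disc inequality.
\end{lemma}

\begin{proof}
We use induction on $\dim K$. Let $X=\{r=0\}$ be the real Zariski
closure of $K$, where $r$ is a real polynomial of degree $d$. Then
$\dim X=\dim K$. The compact semialgebraic set
$K_1=K\cap\overline{X\setminus K}$ lies in the frontier of
$X\setminus K$, so it is empty or has smaller dimension than $K$. Near
each point of $K\setminus K_1$ the sets $X$ and $K$ coincide.

We first check the hypothesis of Lemma~\ref{jets} with $k=2d^n$, by
D'Angelo's argument with unitary matrices \cite{DA82}. Write
$r=|P|^2-|S|^2$, where $P$ and $S$ are holomorphic polynomial mappings
of degree at most $d$ into the same space $\CC^L$. Suppose that
$\gamma$ is regular, $\gamma(0)=x\in K\setminus K_1$, and
$r\circ\gamma$ vanishes to order greater than $2d^n$. The Taylor
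coefficients $P_i$ of $P\circ\gamma$ and $S_i$ of $S\circ\gamma$ then
satisfy $\langle P_i,P_j\rangle=\langle S_i,S_j\rangle$ for
$0\le i,j\le d^n$. So there is a unitary matrix $W$ with $P_i=WS_i$
for $0\le i\le d^n$.

Let $I$ be the ideal of germs at $x$ generated by the components of
$P-WS$. Every element of $I$ vanishes along $\gamma$ to order greater
than $d^n$. The complex variety $\{P=WS\}$ contains $x$ and lies in
$X$. As $K$ contains no analytic disc, $x$ is an isolated point of
this variety. B\'ezout's theorem, applied to $n$ generic linear
combinations of the generators, shows that $I$ has codimension at most
$d^n$. Therefore $(z_i-x_i)^{d^n}\in I$ for every $i$. For an index
with $\gamma_i'(0)\ne0$ this germ vanishes along $\gamma$ to order
exactly $d^n$, a contradiction.

If $K_1=\emptyset$, which includes the case $\dim K=0$, then
Lemma~\ref{jets} finishes the proof. Otherwise let
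$\varphi:\UU\to B(0,M)$ be holomorphic, with
$\dist(\varphi,K)\le\varepsilon$ and $a=|\varphi'(0)|>0$.
Lemma~\ref{jets}, applied on discs of radius $1/2$, gives
$$|\varphi'(\zeta)|\dist(\varphi(\zeta),K_1)\le C\varepsilon^\theta,
\qquad|\zeta|<1/2.$$
There $|\varphi''|\le8M$, so $|\varphi'|\ge a/2$ on the disc of radius
$b=a/(16M)$. Thus the mapping $\zeta\mapsto\varphi(b\zeta)$ stays
within distance $C\varepsilon^\theta/a$ of $K_1$. The induction
hypothesis for $K_1$ gives $\theta_1>0$ with
$$a^2\le C(\varepsilon^\theta/a)^{\theta_1}.$$
This is \eqref{disc} with the exponent $\theta\theta_1/(2+\theta_1)$.
\end{proof}

\subsection{H\"older continuity and algebraicity}

The passage from a gradient bound to H\"older continuity is the
argument of Hardy and Littlewood, localized at a cluster value as in
\cite{FR}.

\begin{proof}[Proof of Theorem~C]
By Lemma~\ref{analytic} or Lemma~\ref{algebraic}, there are $\rho>0$
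and a compact set $K\supset\partial D'\cap\overline{B(q,3\rho)}$ that
satisfies the disc inequality. We claim that for some $\beta\in(0,1)$
\begin{equation}\label{grad}
|f'(z)|\le C\delta(z)^{\beta-1}\qquad\text{whenever }|f(z)-q|<\rho.
\end{equation}
By Cauchy's inequalities it is enough to consider small $\delta(z)$.
Fix $b\in(0,1)$ with $b\diam D'<\rho$. For a unit vector $e$ put
$$\varphi(\zeta)=f(z+b\delta(z)\zeta e),\qquad\zeta\in\UU.$$
The Schwarz lemma gives $\varphi(\UU)\subset B(q,2\rho)$, and
Theorem~A gives $\delta'\circ\varphi\le C\delta(z)^\alpha<\rho$. The
points of $\partial D'$ nearest to $\varphi(\zeta)$ therefore belong
to $K$, and $\dist(\varphi,K)\le C\delta(z)^\alpha$. Now \eqref{disc}
yields $b\delta(z)|f'(z)e|\le C\delta(z)^{\alpha\theta}$, which proves
\eqref{grad}.

Choose $j$ in Lemma~\ref{cones} with $p\in U_j$, and let $\sigma$ be
small. For $z,z'\in D\cap B(p,\sigma)$ put $s=|z-z'|$ and $t=2s/c$.
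Let $\Gamma$ be the polygonal path with successive vertices $z$,
$z+t\nu_j$, $z'+t\nu_j$, $z'$. By \eqref{cone} it lies in $D$, and
$\delta\ge s$ on its middle segment. Using \eqref{cone} on the other
two segments we find
$$\int_\Gamma\delta^{\beta-1}\le Cs^\beta.$$
Thus the integral over $\Gamma$ of the right-hand side of \eqref{grad}
is at most $C_1s^\beta$, with $C_1$ independent of $\sigma$. Decrease
$\sigma$ so that $C_1(2\sigma)^\beta<\rho/3$.

If $|f(z)-q|<2\rho/3$, then $f$ cannot reach $\partial B(q,\rho)$
along $\Gamma$, since up to the first such point it would have moved
by less than $\rho/3$. So \eqref{grad} holds on all of $\Gamma$, and
\begin{equation}\label{holder}
|f(z)-f(z')|\le C_1|z-z'|^\beta<\rho/3.
\end{equation}
Since $q$ is a cluster value at $p$, some $z\in D\cap B(p,\sigma)$
satisfies $|f(z)-q|<\rho/3$. By \eqref{holder}, $|f-q|<2\rho/3$ on all
of $D\cap B(p,\sigma)$. Hence \eqref{holder} holds for every pair of
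points of this set.

For the last assertion, note that $f$ has a cluster value in
$\partial D'$ at each point of $\partial D$, and use the compactness
of $\overline D$.
\end{proof}

In particular, a biholomorphic mapping between two Lipschitz domains
that both satisfy the global hypothesis of Theorem~C extends to a
homeomorphism of the closures, H\"older continuous in both directions.

For the last corollary we use two known theorems, both for $n\ge2$. By
Diederich and Pinchuk \cite{DP03}, a continuous CR mapping between
smooth real-analytic hypersurfaces of finite type in $\CC^n$ extends
holomorphically to a neighborhood of the source. By Webster \cite{We},
a local biholomorphism between Levi nondegenerate real algebraic
hypersurfaces in $\CC^n$ is algebraic.

\begin{corollary}
Let $D,D'\subset\CC^n$, $n\ge2$, be bounded semialgebraic Lipschitz
domains whose boundaries contain no analytic disc. Then every proper
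holomorphic mapping $f:D\to D'$ is algebraic.
\end{corollary}

\begin{proof}
By Theorem~C, $f$ extends continuously to $\overline D$, and it maps
$\partial D$ onto $\partial D'$. In each boundary, the points near
which the boundary is a smooth real algebraic hypersurface form a
dense open subset. So some such piece $H\subset\partial D$ is mapped
into such a piece $H'\subset\partial D'$. Both are of finite type by
Proposition~\ref{dangelo}, and hence $f$ extends holomorphically
across $H$.

The Jacobian of $f$ cannot vanish on an open subset of $H$. The Levi
form of $H$ cannot be degenerate on an open subset either, since where
its rank is locally constant its kernel would integrate to complex
manifolds in $H$. Thus near some point $f$ is a biholomorphism between
Levi nondegenerate real algebraic hypersurfaces. It is algebraic
there, and therefore on $D$.
\end{proof}

\subsection{An open problem}
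Our exponents come from the cone condition and from the patching in
Lemma~\ref{scale}, and they do not approach $1$ when the boundaries
are smooth. We do not know whether \eqref{two} holds with $\alpha=1$
for every proper holomorphic mapping between arbitrary bounded domains
with $C^2$ boundaries.

\end{document}
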